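\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\bg}{\mathbf g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sy}{\mathsf y}
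\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Stable blow-up and random data]{Stable blow-up and random data for supercritical defocusing wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing equation $(\partial_t^2-\Delta)u+|u|^{p-1}u=0$, with $u$ complex valued, on an arbitrary compact Riemannian manifold. For every large odd $p$ and in every sufficiently high dimension, we show that an open set of initial data in $H^s\times H^{s-1}$, $s$ large, leads to blow-up in finite time. No symmetry is imposed. As a consequence, almost sure global well-posedness fails for every nondegenerate randomization in these spaces. The singularity is modelled on a four dimensional implosion, whose unstable modes are cancelled by choosing the position of the singular point in the remaining space variables.
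\end{abstract}
\maketitle

\section{Introduction}

Burq and Tzvetkov \cite{BT1} showed that the ill-posedness of a supercritical wave equation may be confined to a negligible set of data: after randomization of the Fourier coefficients, a strong local solution exists almost surely. They asked whether this can be combined with conservation laws to produce global solutions. For many defocusing equations which are subcritical or critical with respect to the energy, the answer is now known to be positive (see \cite{BT3,SX,Po,OP}, and \cite{BT2,BDNY} for arguments based on invariant measures). For energy supercritical equations, randomization yields global weak solutions \cite{BTT,La}, and the question is whether almost every regular datum has a global regular solution. Klainerman \cite{Kl} conjectured, in dimension three, that singular solutions exist but are unstable, and that generic data lead to global regularity.

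Singular solutions have since been found. Tao \cite{Ta} obtained them for specially designed systems. Following the work of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} on the Schr\"odinger equation, complex valued examples for a pure power were built by Shao, Wei and Zhang \cite{SWZ1,SWZ2} and by Buckmaster and Chen \cite{BC}. Real valued examples are due to Cadiot, Ionescu and Palasek \cite{CIP} and to Shao, Wei and Zhang \cite{SWZ3}. These works construct particular solutions, and they are all compatible with almost sure global regularity. In this paper we show that, for large powers and in high dimension, both generic and almost sure global regularity are false.

Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $d$, without boundary, and let $p$ be an odd integer. We study
\begin{equation}\label{nlw}
(\partial_t^2-\Delta_g)u+|u|^{p-1}u=0,\qquad (u,\partial_tu)|_{t=0}=f=(f_1,f_2),
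\end{equation}
with \emph{complex valued} data in $\cH^s(M)=H^s(M)\times H^{s-1}(M)$. For $s>d/2$ this problem is locally well-posed, and we denote by $T_{\max}(f)$ the forward lifespan.

We use the randomization of \cite{BT1}. Let $(e_n)$ be an orthonormal basis of eigenfunctions of $-\Delta_g$, ordered by increasing eigenvalue. Let $h_n,l_n$ be independent complex random variables with uniformly bounded second moments. To $f=(\sum a_ne_n,\sum b_ne_n)\in\cH^s(M)$ we associate
\begin{equation}\label{rand}
f^\omega=\Big(\sum_nh_n(\omega)a_ne_n,\ \sum_nl_n(\omega)b_ne_n\Big).
\end{equation}
We call \eqref{rand} \emph{nondegenerate} if no $a_n$ or $b_n$ vanishes and the law of each $h_n$, $l_n$ has support $\C$. Here is the main result.

\begin{theorem}\label{thm1}
There exists $p_0$ such that for every odd $p\geq p_0$ there exists $d_0(p)$ with the following property. Let $M$ have dimension $d\geq d_0(p)$ and let $s\geq s_0(p,d)$. Then for every $T>0$ the set $\{f:T_{\max}(f)\leq T\}$ has nonempty interior in $\cH^s(M)$, and every nondegenerate randomization of an element of $\cH^s(M)$ satisfies
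\begin{equation}\label{pos}
\mathbb P\big(T_{\max}(f^\omega)\leq T\big)>0 .
\end{equation}
If in addition $h_n,l_n$ are standard complex Gaussian variables and $|a_n|^{-1}$, $|b_n|^{-1}$ grow at most polynomially, there are $\kappa_1,\kappa_2>0$ such that for all small $T$
\begin{equation}\label{tail}
\exp(-T^{-\kappa_1})\leq\mathbb P\big(T_{\max}(f^\omega)\leq T\big)\leq\exp(-T^{-\kappa_2}).
\end{equation}
\end{theorem}

\begin{remark}
The upper bound in \eqref{tail} is elementary, and is the analogue of the Gaussian lifespan estimate of \cite{BT1}. The lower bound shows that an estimate of this form can be optimal for a defocusing equation, apart from the exponent.
\end{remark}

\begin{remark}\label{dense}
The proof provides smooth data $F_T$, which tend to $0$ in $\cH^1(M)$ as $T\to0$, such that $T_{\max}(f+F_T)\leq T$ whenever $\|f\|_{\cH^s}\leq cT^{-2/(p-1)}$. Thus the data for which blow-up is stable are dense in $\cH^1(M)$. The same statements hold on $\R^d$.
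\end{remark}

\begin{remark}
The closest result is the preprint \cite{OA}. It obtains an open set of blow-up data, and deduces blow-up with positive probability, for a defocusing Schr\"odinger equation on $\mathbb T^{12}$, by exhibiting a stable self-similar solution. We do not use a stable profile.
\end{remark}

\begin{remark}
The numbers $p_0$, $d_0$ and $s_0$ are not explicit. Our proof does not cover real valued solutions, low dimensions or the cubic equation. In particular it does not decide the conjecture of \cite{Kl} in dimension three. It uses no numerical computation.
\end{remark}

Theorem~\ref{thm1} follows from a local statement, which also describes the singularity.

\begin{theorem}\label{thm2}
Let $p\geq p_0$ be odd and $d\geq d_0(p)$. There exist $\beta>1$, an integer $m_0$, $\delta_0>0$ and $F\in C_0^\infty(\R^d;\C^2)$ with the following property. Let $g$ be a smooth metric and $f$ smooth data on the closed unit ball of $\R^d$, with
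\[
\|g-g_{\rm eucl}\|_{C^{m_0}}+\|f-F\|_{C^{m_0}}<\delta_0 .
\]
Then the domain of dependence of the ball contains a point $(t_*,x_*)$, $0<t_*<1$, such that \eqref{nlw} has a smooth solution in the backward light cone of this point (vertex excluded), and in this cone
\[
C^{-1}(t_*-t)^{-\frac{2\beta}{p-1}}\leq|u(t,x)|\leq C(t_*-t)^{-\frac{2\beta}{p-1}} .
\]
Moreover $\beta\to7/6$ as $p\to\infty$.
\end{theorem}

We do not claim that $(t_*,x_*)$ is the earliest singular point.

Let us explain the idea. Consider a self-similar singularity in $\R^{1+4}$, located at the origin, with finitely many unstable modes $\varphi_i$ of relative size $|t|^{-\lambda_i}$. Regard it as a solution in higher dimension which does not depend on the additional variables $y_1,y_2,\dots$, and perturb it by $\sum y_i\varphi_i$. In the backward light cone $|y|\leq|t|$, so this perturbation \emph{decays} provided that $\re\lambda_i<1$. On the other hand, moving the vertex of the cone to $y=a$ changes it by $\sum a_i\varphi_i$. The unstable components of any further small perturbation can therefore be cancelled by a suitable choice of $a$. So we do not need a stable profile. We need one whose modes, other than translations, grow strictly more slowly than translations do.

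We shall prove that a relativistic Euler implosion has this property when $p$ is large. Such implosions, and their relation to \eqref{nlw}, are due to Shao, Wei and Zhang \cite{SWZ1,SWZ2}. The limit $\beta\to7/6$ appears in \cite{SWZ3}, where the phase of the profile is used as a time variable, together with an outgoing property similar to our Proposition~\ref{expand}. We take as time the phase of the \emph{solution}. The fast oscillations of $|u|$ then have a frequency independent of the space variable, and can be treated as in the theory of singular limits \cite{KM}. The combination of damping for high derivatives, a spectral splitting for low derivatives and Brouwer's theorem follows \cite{MRRS}. Lower dimensional profiles were lifted to higher dimension, with finite codimensional stability, in \cite{MRS}. The new points are the use of the additional variables to remove the codimension, and the bound on the growth rates which makes this possible.

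Section~\ref{sec.prof} constructs the profile with the asymptotics that we need, and Section~\ref{sec.rate} bounds its growth rates. In Section~\ref{sec.av} we average out the fast oscillations and estimate high derivatives. Section~\ref{sec.lin} identifies the unstable space in dimension $d$. Theorem~\ref{thm2} is proved in Section~\ref{sec.top} and Theorem~\ref{thm1} in Section~\ref{sec.man}.

\section{The imploding profile}\label{sec.prof}

We set
\[
\alpha=\frac2{p-1},\qquad \ell=1+2\alpha,\qquad c=\ell^{-1/2}.
\]
Let $\bg$ be a Lorentzian metric of signature $(+,-,\dots,-)$. For $u=Re^{i\Phi}$, the equation $\Box_\bg u+|u|^{p-1}u=0$ reads
\begin{equation}\label{mad}
\dv(R^2\nabla\Phi)=0,\qquad \Box_\bg R=R(\sigma^2-R^{p-1}),\qquad \sigma^2=\bg(\nabla\Phi,\nabla\Phi).
\end{equation}
Neglecting $\Box_\bg R$ gives the irrotational relativistic Euler equation
\begin{equation}\label{euler}
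\dv(\sigma^{2\alpha}\nabla\Phi)=0 .
\end{equation}

\subsection{Construction}
In Minkowski space, write $x=(x',x'')\in\R^4\times\R^{d-4}$, $r=|x'|$ and $\rho=r/|t|$, where $t<0$. We look for
\[
\Phi_*=\gamma^{-1}|t|^{-\gamma}\widehat\Phi(\rho),\qquad
\frac{\widehat\Phi'}{\widehat\Phi}=\frac{\gamma v}{1-\rho v},\qquad\widehat\Phi(0)=1,\qquad\beta=1+\gamma .
\]
Here $v(\rho)=\partial_r\Phi_*/\partial_t\Phi_*$, and $\sigma=|t|^{-\beta}\widehat\Phi\sqrt{1-v^2}/(1-\rho v)$. Equation \eqref{euler} becomes $\cD\,v'=\cN$ (see also \cite{SWZ1}), where
\[
\cD=1-\rho^2-2\alpha\frac{(\rho-v)^2}{1-v^2},\qquad
\cN=\ell\beta(1-v^2)-\frac{3v}\rho+3v^2 .
\]
We parametrize the solution by a variable $q$. We write $D=q\partial_q$, and $[\,\cdot\,]_j$ for the coefficient of $q^j$ in a Taylor series at $q=0$.

\begin{proposition}\label{profile}
There exist $\alpha_0,q_0,\kappa>0$ and real analytic functions $\beta(\alpha)$, $\varsigma(\alpha)$ and $(\rho,v)(q,\alpha)$, for $-q_0\leq q\leq1$ and $0\leq\alpha\leq\alpha_0$, such that
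\begin{equation}\label{ode}
-2\varsigma D(\rho,v)=c\,(\cD,\cN).
\end{equation}
One has $\rho(1,\alpha)=0$, and $v$ is an odd analytic function of $\rho$ near $q=1$. For $\alpha=0$,
\begin{equation}\label{lim}
\beta=\frac76,\qquad\varsigma=\frac13,\qquad\rho=\frac{1-q^3}{1+q^3},\qquad
\frac{1-v}{1+v}=\frac{2/9}{1-\kappa q}+O(q^3).
\end{equation}
For $\alpha>0$ one has $\partial_q\rho<0$, $\partial_qv<0$, $v<1$, $\rho v<1$ and
\begin{equation}\label{rhoj}
[\rho]_j=-\frac{2\alpha\kappa^j}{3(3-j)}+O(\alpha^2),\qquad j=1,2 .
\end{equation}
In particular $\Phi_*$ is a smooth solution of \eqref{euler} for $\rho\leq\rho_0:=\rho(-q_0,\alpha)$, and $\rho_0>1$.
\end{proposition}

\begin{proof}
Near the origin the equation has the Briot--Bouquet form $\rho v'=-3v+\ell\beta\rho+\cdots$. It has a unique analytic solution vanishing at $0$, which is odd and analytic in $(\alpha,\beta)$. We regard its graph as an orbit of $\partial_\chi(\rho,v)=c(\cD,\cN)$, with $\chi=0$ at the origin.

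Let first $\alpha=0$ and $\beta=7/6$. Then $\rho=\tanh\chi$, and we put $q=e^{-2\chi/3}$. Equation \eqref{euler} is the linear wave equation, so $\widehat\Phi={}_2F_1(\frac1{12},\frac7{12};2;\rho^2)$ and $v=\widehat\Phi'/(\gamma\widehat\Phi+\rho\widehat\Phi')$. By Gauss' connection formula, $\widehat\Phi=\widehat\Phi_1+(1-\rho^2)^{4/3}\widehat\Phi_2$, where $\widehat\Phi_1,\widehat\Phi_2$ are analytic at $\rho=1$ and
\[
\widehat\Phi_2(1)=\frac{\Gamma(-4/3)}{\Gamma(1/12)\Gamma(7/12)}>0 .
\]
Hence, for some $C_1,C_2,\kappa>0$,
\begin{equation}\label{null}
\gamma\widehat\Phi+(1+\rho)\widehat\Phi'=C_1(1-\kappa q)+O(q^3),\qquad
\gamma\widehat\Phi-(1-\rho)\widehat\Phi'=C_2+O(q^3).
\end{equation}
The quotient of the second expression by the first is $(1-v)/(1+v)$, and their product is $\gamma^2|t|^{2\beta}\sigma^2$. The limit of $v$ at $\rho=1$ is less than $1$ and is a zero of $\cN(1,\cdot)$, so it equals $7/11$. This gives \eqref{lim}. At a zero of $\partial_\chi v$ we would have $\partial_\chi^2v=3v\rho^{-2}\partial_\chi\rho>0$, so $v'>0$ on $[0,1)$. The equation then gives $v'+3v/\rho\geq\beta$, whence
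\begin{equation}\label{lowv}
v\geq\beta\rho/4\qquad(\alpha=0).
\end{equation}

For $(\alpha,\beta)$ near $(0,7/6)$ the vector field has a sink near $(1,7/11)$, with eigenvalues $-2\varsigma$ and $-2\varsigma\mathsf R$. When $\alpha=0$ they are $2\beta-3$ and $-2$, so that $\mathsf R=2/(3-2\beta)$. At $(0,7/6)$ we have $\mathsf R=3$, and there is only one resonant monomial. The Poincar\'e--Dulac theorem with parameters \cite{Bru} provides local coordinates $(X_1,X_2)$, analytic in $(\rho,v,\alpha,\beta)$, in which
\[
\partial_\chi X_1=-2\varsigma X_1,\qquad
\partial_\chi X_2=-2\varsigma\big(\mathsf RX_2+\mathsf C(\alpha,\beta)X_1^3\big).
\]
Let $(X_1^0,X_2^0)$ be the position of our orbit at a fixed large $\chi$. We have $X_1^0\neq0$, because by \eqref{lim} the orbit approaches the sink at the slow rate. The orbit lies on a curve $X_2=CX_1^3$ if and only if
\begin{equation}\label{match}
(3-\mathsf R)X_2^0-\mathsf C\,(X_1^0)^3=0 .
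\end{equation}
For $\alpha=0$ the line $\rho=1$ is invariant, analytic and tangent to the $X_1$ axis. Comparing Taylor coefficients, we see that it is a curve $X_2=C(\beta)X_1^3$ with $\mathsf C=(3-\mathsf R)C(\beta)$. The left side of \eqref{match} is then $(3-\mathsf R)\big(X_2^0-C(\beta)(X_1^0)^3\big)$. The second factor is not zero, since the orbit lies in $\rho<1$. So $\beta=7/6$ is a simple zero, and the implicit function theorem gives $\beta(\alpha)$. With $q=e^{-2\varsigma\chi}$, the coordinates $X_1$ and $X_2$ are multiples of $q$ and $q^3$. This continues the orbit analytically to small negative $q$.

For $j=1,2$, the first equation in \eqref{ode} and \eqref{lim} give
$-\frac{2j}3[\rho]_j=-2[\rho]_j-\frac49\alpha\kappa^j+O(\alpha^2)$, which is \eqref{rhoj}. Thus
\begin{equation}\label{rhoq}
-\partial_q\rho=6q^2\big(1+O(q)\big)+\frac{\alpha\kappa}3\big(1+O(|q|+\alpha)\big).
\end{equation}
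The stated inequalities follow from \eqref{lim} and \eqref{rhoq} for $|q|\leq q_0$, if $q_0$ is small. For $q\geq q_0$ they follow by continuity from the case $\alpha=0$.
\end{proof}

\subsection{The level sets of the phase expand}
To any $\Phi>0$ with future timelike gradient we associate $\tau,\Omega,U,\bT,h,k$ by
\begin{equation}\label{geom}
\Phi=\frac{e^{\gamma\tau}}\gamma,\quad\Omega=e^{-\gamma\tau}\sigma,\quad
U=\frac{\nabla\Phi}\sigma,\quad\bT=\frac U\Omega,\quad
\Omega^2\bg=d\tau^2-h,\quad k=\tfrac12\mathcal L_\bT h .
\end{equation}
Thus $\bT\tau=1$, $h$ is a Riemannian metric on the level sets of $\tau$, and $k$ is their second fundamental form for $\Omega^2\bg$.

For $\Phi_*$, let $\be$ be the outward radial $h$-unit vector tangent to the level sets, and let $\bS=-t\partial_t-x\cdot\partial_x$. Then
\begin{equation}\label{frame}
\Omega=\frac{\sqrt{1-v^2}}{|t|(1-\rho v)},\quad
\bT=\frac{\partial_t-v\partial_r}{\Omega\sqrt{1-v^2}},\quad
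\be=\frac{\partial_r-v\partial_t}{\Omega\sqrt{1-v^2}},\quad
\be\rho=\frac{(1-\rho v)^2}{1-v^2}.
\end{equation}
On functions of $(t,x')$ we have $\bT=\bS+w\be$, where $w=(\rho-v)/(1-\rho v)$.

\begin{proposition}\label{expand}
If $q_0$ and then $\alpha>0$ are small enough, there is $k_0>0$ such that $\Phi_*$ satisfies $k\geq k_0h$ for $\rho\leq\rho_0$, in every dimension $d\geq4$.
\end{proposition}

\begin{proof}
The eigenvalues of $k$ in the radial, $x''$ and angular directions are
\[
\be w=1-\frac{(1-\rho^2)v'}{1-v^2},\qquad
\bT\log\Omega=1+\frac{w^2\,\be v}{1-v^2},\qquad
\bT\log(\Omega r)=\frac{w^2\,\be v}{1-v^2}+\frac{\rho-v}{\rho(1-v^2)} .
\]
Since $v'>0$, it suffices to prove that $\be w>0$, for this implies $w/\rho>0$. When $\alpha=0$ and $\rho<1$, the equation and \eqref{lowv} give
\[
\be w=1-\beta+\frac{3v(1-\rho v)}{\rho(1-v^2)}\geq-\frac16+\frac78\cdot\frac12>0 .
\]
This settles the range $q\geq q_0$ by continuity. For $|q|\leq q_0$ we write
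\[
\be w=1-\frac\cN{1-v^2}-\frac{2\alpha(\rho-v)^2}{(1-v^2)^2}\,\frac{\partial_qv}{\partial_q\rho}.
\]
By \eqref{lim}, $2|\partial_qv|(1+v)^{-2}=2\kappa/9$ at $q=\alpha=0$. With \eqref{rhoq}, we get $\be w\geq1-\frac23-O(|q|+\alpha)$.
\end{proof}

\section{A bound on the growth rates}\label{sec.rate}

In this section $d=4$. Since $\bS\Phi_*=\gamma\Phi_*$, a perturbation with $\bS\phi=(\gamma+\lambda)\phi$ has relative size $|t|^{-\lambda}$. The five translations $\partial_\mu\Phi_*$ have $\lambda=1$. We show that all other modes grow more slowly.

\begin{proposition}\label{rate}
Let $\alpha>0$ be small enough. Let $\phi\neq0$ be a smooth solution, for $\rho\leq\rho_1$ with $1\leq\rho_1\leq\rho_0$, of the linearization of \eqref{euler} at $\Phi_*$. Assume that $(\bS-\gamma-\lambda)^j\phi=0$ for some $j\geq1$, with $\re\lambda\geq1$. Then $\lambda=1$ and $\phi$ is a linear combination of the $\partial_\mu\Phi_*$.
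\end{proposition}

\subsection{Reduction to an ordinary differential equation}
We may assume that the angular part of $\phi$ is a spherical harmonic of degree $l$, and we put $L=l(l+2)$. The linearized equation has Lagrangian $\sigma^{2\alpha}(\bg(\nabla\phi,\nabla\phi)+2\alpha(U\phi)^2)$. The vector field $\bK=c\,\be-(w/c)\bT$ commutes with $\bS$, and \eqref{frame} gives
\begin{gather*}
\bK\rho=c\cD,\qquad\bK\log r=\frac c\rho\Big(1+2\alpha\frac{v(\rho-v)}{1-v^2}\Big),\qquad
\frac{c^2-w^2}{\Omega^2r^2}=\frac{c^2\cD}{\rho^2}=:V_1,\\
(\bS\phi)^2-(\bK\phi)^2=(c^2-w^2)\big(\ell(\bT\phi)^2-(\be\phi)^2\big).
\end{gather*}
In the region $q>0$ we use coordinates $(\tau_*,\chi)$ with $\partial_{\tau_*}=\bS$, $\partial_\chi=\bK$ and $q=e^{-2\varsigma\chi}$. The sonic cone $q=0$ lies in $\rho<1$, and $w=c$, $\bK=-\bS$ on it. Since $\bK(\tau-\tau_*+\chi)=1-w/c$, the function $\tau_*-\chi$ is smooth across this cone. The area element is $dt\,dr=c^{-1}\Omega^{-2}(c^2-w^2)\,d\tau_*d\chi$, so the action is a multiple of
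\[
\int Y^2\big((\bS\phi)^2-(\bK\phi)^2-LV_1\phi^2\big)\,d\tau_*d\chi,\qquad Y=\sigma^\alpha r^{3/2}.
\]
Put $b_0=\frac32-\alpha\beta=-\bS\log Y$ and $\Upsilon=\bK\log Y$. Then
\[
(\partial_{\tau_*}^2-\partial_\chi^2+V_0+LV_1)(Y\phi)=0,\qquad V_0=\bK\Upsilon+\Upsilon^2-b_0^2 .
\]
If $\bS\phi=(\gamma+\lambda)\phi$, we write $Y\phi=e^{-\varsigma\theta(\tau_*-\chi)}G(q)$ with $\theta=(b_0-\gamma-\lambda)/\varsigma$, and obtain
\begin{equation}\label{mode}
D(D-\theta)G=\cV G,\qquad\cV=\frac{V_0+LV_1}{4\varsigma^2}=\sum_{j\geq1}\nu_jq^j .
\end{equation}
We call $\theta$ an \emph{eigenvalue} if \eqref{mode} has a nonzero solution which is smooth at $q=0$ and tends to $0$ as $q\to1$. Both points are regular singular, with exponents $0,\theta$ and $l+\frac32,-l-\frac12$ respectively. A solution which is smooth at $0$ is analytic there, and so is determined by its values for $q>0$. The condition $\re\lambda\geq1$ becomes
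\[
\re\theta\leq\theta_*:=(b_0-\beta)/\varsigma=1+O(\alpha).
\]
The translations show that $\theta_*$ is an eigenvalue for $l=0$ and $l=1$.

\begin{lemma}\label{pot}
Let $K=L+\frac34$. The following holds uniformly in $l$ as $\alpha\to0^+$. On a fixed complex disc $|q|\leq2q_1$, the function $\cV/K$ converges to $9q^3(1-q^3)^{-2}$. One has
\begin{equation}\label{nu}
\nu_1=\frac{\alpha\kappa}2\Big(L+\frac{21}4\Big)(1+O(\alpha)),\qquad\nu_2\asymp\alpha K,\qquad\nu_3\asymp K .
\end{equation}
Finally $\cV$, $D\cV$ and $(D-a)^2\cV$ are positive on $(0,1)$, for all $a\leq2$.
\end{lemma}

\begin{proof}
The functions $(1-q)^2V_0$ and $(1-q)^2V_1$ are analytic in $(q,\alpha)$ up to $q=1$. For $\alpha=0$ we have $V_1=\sinh^{-2}\chi$ and $V_0=\frac34V_1$, which gives the limit. We now compute modulo $O(\alpha^2)$. From \eqref{ode} and \eqref{rhoj},
\[
[V_1]_1=\tfrac29\alpha\kappa,\quad[V_1]_2=\tfrac89\alpha\kappa^2,\qquad
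[\bK\log r]_1=\tfrac19\alpha\kappa,\quad[\bK\log r]_2=\tfrac49\alpha\kappa^2 .
\]
For $\alpha=0$ we have $\bK\log|t|=\rho$, so \eqref{null} gives $\bK\log\sigma=-\beta+\frac13\frac{\kappa q}{1-\kappa q}+O(q^3)$. Hence $[\Upsilon]_1=\frac12\alpha\kappa$ and $[\Upsilon]_2=\alpha\kappa^2$. Since $[\Upsilon]_0=b_0$, we have $[V_0]_j=(3-\frac{2j}3)[\Upsilon]_j$ for $j=1,2$, that is
\[
[V_0]_1=\tfrac76\alpha\kappa,\qquad[V_0]_2=\tfrac53\alpha\kappa^2 .
\]
This proves \eqref{nu}. For $0\leq a\leq2$, positivity on a small fixed interval $(0,q_2]$ follows from $\nu_1,\nu_2>0$ and $\nu_3\asymp K$. On $[q_2,1)$ it follows from the case $\alpha=0$, after multiplication by the appropriate power of $1-q$. For $a<0$, expand the square.
\end{proof}

\subsection{A monotonicity formula}
Write $\theta=a+ib$, $n=|G|^2$ and $e=|DG|^2$. From \eqref{mode} we get $(D-\theta)(\bar GDG)=e+\cV n$. Eliminating $\im(\bar GDG)$ gives the first of the identities
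\begin{equation}\label{ne}
\big((D-a)^2+b^2\big)Dn=2(D-a)(e+\cV n),\qquad(D-2a)e=\cV\,Dn ,
\end{equation}
and the second is immediate. The next lemma is in the spirit of the Sonine--P\'olya theorem.

\begin{lemma}\label{sonine}
Let $a\leq2$, and set $\sy=q^{-a}Dn$ and $\mathcal S=2\sy D^2\sy-(D\sy)^2+(b^2-4\cV)\sy^2$. If $\sy>0$ and $\mathcal S>0$ at some point of $(0,1)$, then $G$ does not tend to $0$ as $q\to1$.
\end{lemma}

\begin{proof}
By \eqref{ne}, $(D^2+b^2-4\cV)\sy=2q^{-a}\big(ae+n(D-a)\cV\big)$. Differentiating once more, we find
\[
D\mathcal S=8\sy^2D\cV+4q^{-a}\sy\big(a^2e+n(D-a)^2\cV\big).
\]
So $\mathcal S$ is nondecreasing as long as $\sy\geq0$, while $\mathcal S\leq0$ at a zero of $\sy$. Hence $\sy$ remains positive, and $n$ increases up to $q=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{rate}}
Let $\theta$ be an eigenvalue with $a\leq\theta_*$, and put $\zeta=1-\theta$. We write $G=\sum G_jq^j$, and similarly for $n$ and $e$. Note that $\zeta G_1=\nu_1G_0$, and that $G_0\neq0$ if $\zeta\neq0$.

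\smallskip
\emph{Step 1: $a<1$ is impossible.} With $G_0=1$ we have $n_1=2(1-a)\nu_1/|\zeta|^2>0$. Thus $\sy=n_1q^{1-a}(1+O(q))$ and $\mathcal S=(|\zeta|^2+O(q))\sy^2$, which contradicts Lemma~\ref{sonine}.

We now consider a sequence $\alpha\to0$, with degrees $l$ and eigenvalues $\theta$ such that $1\leq a\leq\theta_*$. We shall prove that $\zeta\to0$ and that eventually $l\leq1$. We pass to subsequences freely.

\smallskip
\emph{Step 2: $\zeta\to0$.} Suppose that $|\zeta|$ is bounded below, so that $|b|\asymp|\zeta|$, and take $G_0=1$. Then $e_1=0$, $e_2=\nu_1^2/|\zeta|^2$, and \eqref{ne} gives
\begin{equation}\label{rec}
\begin{aligned}
j\big((j-a)^2+b^2\big)n_j&=2(j-a)\Big(e_j+\sum_{i=1}^j\nu_in_{j-i}\Big),\\
(j-2a)e_j&=\sum_{i=1}^{j-1}(j-i)\nu_in_{j-i}.
\end{aligned}
\end{equation}
Put
\[
\varkappa=K|\zeta|^{-2},\qquad\varrho=\min\big(q_1,(\varkappa\alpha)^{-1},\varkappa^{-1/3}\big),\qquad
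\mathsf m=(\varkappa\alpha\varrho)^2+\varkappa\varrho^3\leq2 .
\]
Either $\varrho=q_1$ or $\mathsf m\geq1$. In both cases $\varkappa\alpha^2\varrho+\varkappa\alpha\varrho^2=o(\mathsf m)$. (In the second case, use $(\varkappa\alpha\varrho^2)^2=\alpha(\varkappa\alpha\varrho)(\varkappa\varrho^3)\leq\alpha$.) Since $1-a=O(\alpha)$, \eqref{nu} and \eqref{rec} yield
\[
n_1\varrho=o(\mathsf m),\qquad n_2\varrho^2=c_2(\varkappa\alpha\varrho)^2+o(\mathsf m),\qquad
n_3\varrho^3=c_3\varkappa\varrho^3+c_3'(\varkappa\alpha\varrho)^3+o(\mathsf m),
\]
with positive $c_2,c_3,c_3'\asymp1$. Moreover $(j-a)^2+b^2\geq|\zeta|^2$, and $|\nu_i|\varrho^i|\zeta|^{-2}$ is bounded by $C2^{-i}$ for all $i$ and by $C2^{-i}\mathsf m$ for $i\geq3$. By induction, $|n_j|\varrho^j\leq C^j\mathsf m$ for all $j\geq1$.

It follows that $(n(\varrho Q)-1)/\mathsf m$ converges, near $Q=0$, to a holomorphic function $c'Q^i+\cdots$ with $c'>0$ and $i\in\{2,3\}$. So a positive multiple of $\sy(\varrho Q)$ converges, with its derivatives, to $Q^{i-1}(1+O(Q))$ for small $Q>0$. At a small fixed $Q$ we thus eventually have $\sy>0$ and $2\sy D^2\sy-(D\sy)^2>0$. We also have $4\cV(\varrho Q)\leq C|\zeta|^2Q\leq b^2$ there. This contradicts Lemma~\ref{sonine}.

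\smallskip
\emph{Step 3: $l\leq1$.} We may assume that $l$ is constant or that $l\to\infty$. Put $\varrho=1$ in the first case and $\varrho=\min((K\alpha)^{-1},K^{-1/3})$ in the second. Then $\cV(\varrho Q)\to\cV_\infty(Q)$, where
\[
\cV_\infty=9KQ^3(1-Q^3)^{-2}\ \text{ on }(0,1),\qquad\text{or}\qquad
\cV_\infty=A_1Q+A_3Q^3\ \text{ on }(0,\infty),
\]
with $A_1,A_3\geq0$ not both zero. Normalize $|G_0|+\varrho|G_1|=1$. The recursion $j(j-\theta)G_j=\sum\nu_iG_{j-i}$ is nondegenerate for $j\geq2$. So $G(\varrho Q)$ converges to a nonzero solution $G_\infty$ of $Q^2G_\infty''=\cV_\infty G_\infty$, analytic at $0$.

The function $\tilde G=q^{-\theta/2}G$ solves $D^2\tilde G=(\theta^2/4+\cV)\tilde G$, and $\re\theta^2>0$. Hence $|\tilde G|^2$ is convex in $\log q$. As it vanishes at $q=1$, it is nonincreasing. Therefore $Q^{-1/2}|G_\infty|$ is nonincreasing, and in particular $G_\infty(0)\neq0$. The relation $\zeta\varrho G_1=\nu_1\varrho G_0$ now shows that $\nu_1\varrho\to0$. So in the second case $A_1=0$, $\varrho=K^{-1/3}$ and $G_\infty$ is a decaying Airy function. In the first case $G_\infty$ is bounded near $1$, hence vanishes there. In both cases $G_\infty$ is a multiple of a positive, convex, decreasing function. Thus $\Gamma:=-G_\infty'(0)/G_\infty(0)>0$, and
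\begin{equation}\label{shift}
\theta-1=\nu_1\varrho\,\big(\Gamma^{-1}+o(1)\big).
\end{equation}
If $l\to\infty$, this gives $a-1\asymp\alpha K^{2/3}$, which contradicts $a\leq\theta_*=1+O(\alpha)$.

So $l$ is constant, and we write $\Gamma=\Gamma_l$. In the variable $\chi$, the function $\tilde G_l=q^{-1/2}G_\infty/G_\infty(0)$ vanishes at $\chi=0$ and satisfies
\[
\tilde G_l''=\Big(\frac19+\frac{(l+\frac12)(l+\frac32)}{\sinh^2\chi}\Big)\tilde G_l,\qquad
\tilde G_l=e^{\chi/3}-\Gamma_le^{-\chi/3}+O(e^{-5\chi/3}).
\]
The operator $\partial_\chi-(l+\frac32)\coth\chi$ maps $\tilde G_l$ to a multiple of $\tilde G_{l+1}$. Hence $\Gamma_{l+1}/\Gamma_l=(l+\frac{11}6)/(l+\frac76)$. Now
\[
\Big((l+1)(l+3)+\frac{21}4\Big)\Big(l+\frac76\Big)-\Big(l(l+2)+\frac{21}4\Big)\Big(l+\frac{11}6\Big)=\frac43\,l(l+3).
\]
So $(L+\frac{21}4)/\Gamma_l$ has the same value for $l=0$ and $l=1$, as the translations require, and is strictly larger for $l\geq2$. Formula \eqref{shift} also applies to $\theta_*$, with $l=0$. In view of \eqref{nu}, $l\geq2$ would give $a>\theta_*$. Hence $l\leq1$.

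\smallskip
\emph{Step 4: the degrees $0$ and $1$.} For $\theta$ near $1$, let $G^0_\theta=\zeta+\nu_1q+\cdots$ be the solution of \eqref{mode} analytic at $0$, and let $G^1_\theta\sim(1-q)^{l+3/2}$ be the solution vanishing at $1$. For $\alpha>0$, $G_\theta^0$ spans the solutions smooth at $0$. The Wronskian $\mathcal W(\theta,\alpha)$ of $G^0_\theta$ and $G^1_\theta$ at $q=1/2$ is holomorphic in $\theta$ and continuous in $\alpha\geq0$. For $\alpha=0$ we have $G^0_\theta=\zeta(1+O(q^3))$. Since $\Gamma_l\neq0$, the function $\mathcal W(\cdot,0)$ has a simple zero at $1$. By Rouch\'e's theorem $\mathcal W(\cdot,\alpha)$ has exactly one zero in a fixed neighbourhood of $1$, and this zero is simple. It must be $\theta_*$, and the corresponding modes are the translations.

It remains to exclude Jordan chains. Such a chain would give a solution $\dot G$ of $D(D-\theta_*)\dot G-\cV\dot G=DG$, smooth at $0$ and vanishing at $1$, where $G=G^0_{\theta_*}=CG^1_{\theta_*}$. Then $\dot G-\partial_\theta G^0_\theta$ and $\dot G-C\partial_\theta G^1_\theta$, taken at $\theta_*$, would both be multiples of $G$. This forces $\partial_\theta\mathcal W(\theta_*,\alpha)=0$, a contradiction.
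\qed

\smallskip
From now on $p$ is fixed, so large that Propositions~\ref{profile}, \ref{expand} and \ref{rate} hold and $0<\gamma<1/2$.

\section{Averaging and high derivatives}\label{sec.av}

Let $d\geq4$. We consider $\Box_\bg u+|u|^{p-1}u=0$ near the origin of $\R^{1+d}$. The metric $\bg$ is smooth and equals the Minkowski metric at the origin. We assume that their difference is bounded by $1$ in $C^{m'}$, where $m'$ is as large as the estimates below require. All constants are uniform in $\bg$.

\subsection{The phase as a time variable}
Let $u=Re^{i\Phi}$ be a solution, and use the notation \eqref{geom} for its phase. We describe the level sets of $\tau$ as graphs
\[
x=e^{-\tau}\xi,\qquad t=-e^{-\tau}H(\tau,\xi).
\]
We put $\epsilon=e^{-\gamma\tau}$ and $N=e^\tau/\Omega$, and define real functions $A,B,Z$ by
\begin{equation}\label{ABZ}
R^{p-1}=\sigma^2(1+\epsilon A),\qquad B=\bT\log(1+\epsilon A),\qquad N=Z(1+\epsilon A)^{\frac2{p+3}} .
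\end{equation}
Then $R^2\sigma=(e^{\beta\tau}/Z)^\ell$. The profile corresponds to $A=B=0$ and to functions $H_*,Z_*$ which depend only on $\xi'$, where $\xi=(\xi',y)\in\R^4\times\R^{d-4}$.

We work on the closure of the smooth bounded domain
\[
\cB=\cB(\rho_1)=\{\xi:|\xi|<\rho_1H_*(\xi')\},\qquad1<\rho_1\leq\rho_0 .
\]
For the profile, the lateral boundary $\xi\in\partial\cB$ is the spacelike cone $|x|=\rho_1|t|$. If $\bT=\partial_\tau+\bb\cdot\nabla_\xi$ and $\nu$ is the exterior $h$-unit normal, this says that
\begin{equation}\label{out}
h(\bb,\nu)>1\quad\text{on }\partial\cB .
\end{equation}
As long as \eqref{out} holds, the region under study lies in the domain of dependence of its first level set, and no boundary condition is needed.

We call a quantity \emph{regular} if it has the form $\cF_0+\epsilon\cF_1$, where $\cF_0$ and $\cF_1$ are smooth functions of $\xi$ and of the $\xi$-derivatives of order at most $4$ of $(H,Z,A,B)$, near the values taken by the profile. We require that $\cF_0$ be independent of $\tau$ and $\bg$, and that the derivatives of $\cF_1$ in the above arguments be bounded uniformly in $\tau$ and $\bg$. We write $\cO(\epsilon)$ for $\epsilon\cF_1$. In the rescaled variables the metric is flat up to $O(e^{-\tau})$, so it contributes only to $\cO(\epsilon)$.

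\begin{lemma}\label{slow}
One has $\bb=\xi-Z\nabla H/\sqrt{1-|\nabla H|^2}+\cO(\epsilon)$ and
\begin{align}
\partial_\tau H+\xi\cdot\nabla H-H&=-Z\sqrt{1-|\nabla H|^2}+\cO(\epsilon),\label{eqH}\\
\ell\,\bT\log Z&=\ell\beta-Z\dv\frac{\nabla H}{\sqrt{1-|\nabla H|^2}}+\cO(\epsilon).\label{eqZ}
\end{align}
Let $\varpi=\sqrt{p+3}$. There is a smooth function $\cG$ of $\xi$ and of the derivatives of $(H,Z)$ of order at most $3$ such that $z=e^{i\varpi\Phi}(\varpi A+iB-\epsilon\cG/\varpi)$ satisfies
\begin{equation}\label{eqz}
\bT z=\gamma z+e^{i\varpi\Phi}\big(\varpi AB+i\varpi^{-2}B^2\big)+\cO(\epsilon).
\end{equation}
\end{lemma}

\begin{proof}
In the flat case $U=(1,-\nabla H)/\sqrt{1-|\nabla H|^2}$, $\Omega=\sqrt{1-|\nabla H|^2}\,\partial_t\tau$ and $\partial_t\tau=e^\tau(H-\xi\cdot\nabla H-\partial_\tau H)^{-1}$. This gives $\bb$ and \eqref{eqH}. Let $\cM=-e^{-\tau}\dv U$. It is a rescaled mean curvature, equal to $\dv(\nabla H/\sqrt{1-|\nabla H|^2})$ in the flat case. The first equation in \eqref{mad} is $\bT\log(R^2\sigma)=N\cM$, which gives \eqref{eqZ}. With $\Lambda=\log R$, it can also be written
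\begin{equation}\label{TL}
(p+3)\bT\Lambda=B+2N\cM .
\end{equation}

Modulo derivatives along the level sets, $\Omega^{-2}\Box_\bg$ equals $\bT^2+(\bT\log\Omega-N\cM)\bT$, and we have just seen that $\bT\log\Omega-N\cM=-2\bT\Lambda-\gamma$. The second equation in \eqref{mad} thus becomes
\[
\bT^2\Lambda-\gamma\bT\Lambda-(\bT\Lambda)^2=-\epsilon^{-1}A+\cdots .
\]
Here and below, the dots denote a regular quantity whose leading part $\cF_0$ involves only $(H,Z)$. Indeed the tangential terms contain only $\xi$-derivatives of $H$, $N$ and $\Lambda=\alpha\beta\tau-\alpha\log Z+\cO(\epsilon)$. By \eqref{ABZ}, \eqref{eqH} and \eqref{eqZ},
\[
\bT(N\cM)=\tfrac2{p+3}BN\cM+\cdots .
\]
We apply $\bT$ to \eqref{TL}. The two terms in $BN\cM$ cancel, and we obtain
\begin{equation}\label{AB}
\bT A=\epsilon^{-1}B+\gamma A+AB,\qquad
\bT B=-\varpi^2\epsilon^{-1}A+\gamma B+\varpi^{-2}B^2+\cG+\cO(\epsilon),
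\end{equation}
the first equation being the definition of $B$. Since $\bT\Phi=\epsilon^{-1}$, and $\bT(\epsilon\cG)=\cO(\epsilon)$ by \eqref{eqH} and \eqref{eqZ}, this gives \eqref{eqz}.
\end{proof}

We set
\[
\Psi=(H-H_*,Z-Z_*,z),\qquad X^j=H^{j+1}(\cB;\R)\times H^j(\cB;\R)\times H^j(\cB;\C).
\]
By \eqref{ABZ} and \eqref{TL}, any small smooth value of $\Psi$ at a large $\tau$ defines a spacelike hypersurface and Cauchy data for $u$ on it. Without the terms $\cO(\epsilon)$, the system \eqref{eqH}, \eqref{eqZ} is the flat equation \eqref{euler}, and $(H_*,Z_*)$ is a stationary solution. We denote by $\bL$ the direct sum of its linearization and of the operator $z\mapsto-\bb_*\cdot\nabla z+\gamma z$, where $\bb_*$ is the value of $\bb$ for the profile.

\subsection{The energy estimate}
The difference $\partial_\tau\Psi-\bL\Psi$ loses derivatives. The next result compensates for this loss.

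\begin{proposition}\label{apriori}
Let $j\geq d+10$. There exist $m\geq j$, $\delta_1>0$ and $C$ with the following property. Let $u$ be a smooth solution for $\tau_1\leq\tau<\tau_2$, $\xi\in\overline\cB$, where $\tau_1\geq1/\delta_1$. Assume that $\|\Psi(\tau_1)\|_{X^{m+10}}\leq1$ and that $\|\Psi\|_{X^j}\leq\delta_1$ on $[\tau_1,\tau_2)$. Then \eqref{out} holds and
\begin{equation}\label{main}
\|\partial_\tau\Psi-\bL\Psi\|_{X^j}\leq C\big(\|\Psi\|_{X^j}^{3/2}+\epsilon\big)
\end{equation}
on this interval. If $\tau_2<\infty$, the solution continues smoothly beyond $\tau_2$.
\end{proposition}

\begin{proof}
\emph{Step 1: a symmetric system.} Write $\Box_\bg=\bg^{\mu\nu}\partial_\mu\partial_\nu+\Gamma^\mu\partial_\mu$ and $J_\mu=\partial_\mu u/u$. The equation is
\begin{equation}\label{eqJ}
\bg^{\mu\nu}(\partial_\mu J_\nu+J_\mu J_\nu)+\Gamma^\mu J_\mu+R^{p-1}=0 .
\end{equation}
We differentiate it, and regard each $J_\lambda$ as a scalar function:
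\begin{equation}\label{dJ}
\Box_\bg J_\lambda+2J^\mu\partial_\mu J_\lambda+(p-1)R^{p-1}\re J_\lambda
=-\partial_\lambda\bg^{\mu\nu}(\partial_\mu J_\nu+J_\mu J_\nu)-\partial_\lambda\Gamma^\mu J_\mu .
\end{equation}
Put
\[
W=e^{-\beta\tau}J,\qquad\Pi=e^{-\beta\tau}\bT J,\qquad P=e^{-\tau}\re J=\epsilon^{-1}\re W,\qquad
\cY=(H,W,\nabla W,\Pi,P).
\]
In this proof, a ``function of'' certain variables is a smooth function of these variables and of $\xi$, whose derivatives are bounded uniformly in $\tau$ and $\bg$. Since $\im W_\mu=U_\mu/N$, the quantities $N$, $\nabla H$, $h$ and $\bb$ are functions of $(H,W)$. Hence $k$, $\bT\log\Omega$, $\nabla\log\Omega$ and $e^{-(1+\beta)\tau}\partial J$ are functions of $\cY$. So is $A$, because the real part of \eqref{eqJ} reads
\[
A=-N^2e^{-(1+\beta)\tau}\big(\bg^{\mu\nu}(\partial_\mu\re J_\nu+\re J_\mu\re J_\nu)+\Gamma^\mu\re J_\mu\big),
\]
and so are $Z$ and $B=(p-1)\bT\log R-2\bT\log\sigma$.

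We have $\Omega^{-2}\im J^\mu\partial_\mu=\epsilon^{-1}\bT$, $\Omega^{-2}R^{p-1}=\epsilon^{-2}+\epsilon^{-1}A$ and
\[
\Omega^{-2}\Box_\bg=\bT^2-\Delta_h+(\operatorname{tr}k)\bT-(d-1)\big((\bT\log\Omega)\bT-h(\nabla\log\Omega,\nabla\,\cdot\,)\big).
\]
We multiply \eqref{dJ} by $\Omega^{-2}e^{-\beta\tau}$. The largest term on the right carries the bounded factor $e^{(\beta-2)\tau}$. We obtain
\begin{equation}\label{sys}
\begin{aligned}
\bT\Pi&=\Delta_hW-2i\epsilon^{-1}\Pi-(p-1)\epsilon^{-1}P+\cF,\\
\bT W&=\Pi-\beta W,\qquad\bT P=\epsilon^{-1}\re\Pi-P,
\end{aligned}
\end{equation}
where $\cF$ is a function of $\cY$. The large coefficients in \eqref{sys} do not depend on $\xi$.

\smallskip
\emph{Step 2: low norms.} By \eqref{TL}, $P=e^{-\tau}\partial\log R$ is regular, and so is $W=\epsilon P+iU/N$. By Lemma~\ref{slow} and \eqref{AB}, the quantities $\bT H$, $\bT Z$, $\bT N$, $\epsilon\bT A$ and $\epsilon\bT B$ are regular. Hence $\Pi=(\bT+\beta)W$ and $k$ are regular. Consequently $\cY$ is $O(\|\Psi\|_{X^j}+\epsilon)$-close in $C^0$ to a fixed smooth function $\cY_*(\xi)$. Likewise $h$, $\bb$ and $k$ are close to their values for the profile. For $\delta_1$ small we get \eqref{out} and, by Proposition~\ref{expand}, $k\geq\frac12k_0h$. Also $\|\cY(\tau_1)\|_{H^m}\leq C_m$.

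We make the bootstrap assumption $\|\cY\|_{H^m}\leq\mathsf M$. If $\delta_1$ is small in terms of $m$ and $\mathsf M$, interpolation gives $\|\cY-\cY_*\|_{H^{m-1}}\leq1$. The constants $C_m$ below are therefore independent of $\mathsf M$.

\smallskip
\emph{Step 3: the top order.} Let now $\nabla$ be the connection of $h$, and measure tensors with $h$. Set
\[
\cE=\int_\cB\big(|\nabla^m\Pi|^2+|\nabla^{m+1}W|^2+(p-1)|\nabla^mP|^2\big)\,d{\rm vol}_h .
\]
Then $1+\cE^{1/2}$ and $1+\|\cY\|_{H^m}$ are comparable, with constants $C_m$. For a covariant tensor $\Xi$ of rank at least $m$ and a function $\varphi$,
\begin{gather*}
\bT|\Xi|^2\leq2\re\langle\mathcal L_\bT\Xi,\Xi\rangle-mk_0|\Xi|^2,\\
\frac d{d\tau}\int_\cB\varphi=\int_\cB(\bT\varphi+\varphi\operatorname{tr}k)-\int_{\partial\cB}\varphi\,h(\bb,\nu).
\end{gather*}
We apply $\nabla^m$ to the equations for $\Pi$ and $P$, and $\nabla^{m+1}$ to the equation for $W$. In $d\cE/d\tau$ the terms containing $\epsilon^{-1}$ cancel exactly. The terms $\Delta_h\nabla^mW$ and $\nabla^{m+1}\Pi$ combine into a divergence. Its boundary contribution is at most $\int_{\partial\cB}2|\nabla^m\Pi||\nabla^{m+1}W|$, which is absorbed thanks to \eqref{out}.

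There remain $\nabla^m\cF$ and the commutators, which are generated by
\[
[\mathcal L_\bT,\nabla]\Xi=\nabla k*\Xi,\qquad[\nabla,\Delta_h]\Xi={\rm Rm}*\nabla\Xi+\nabla{\rm Rm}*\Xi .
\]
Here $*$ denotes contractions, and the terms in which $\Xi$ is not differentiated are absent when $\Xi$ is a scalar. The curvature ${\rm Rm}$ of $h$ is affine in $\nabla\cY$, with coefficients which are functions of $\cY$. The only terms containing $m$ derivatives of $\cY$ are thus
\[
\partial_\cY\cF\cdot\nabla^m\cY,\qquad\nabla^mk*\nabla W,\qquad\nabla^{m-1}{\rm Rm}*\nabla W .
\]
The last two arise from $\Xi=W$ or $\nabla W$, with all the remaining derivatives falling on $k$ or ${\rm Rm}$. So their coefficients do not depend on $m$. Every other term is a product of derivatives of $\cY$, each of order at most $m-1$, and of total order at most $m$. For $m>d+2$, its $L^2$ norm is at most $C_m$. Therefore
\begin{equation}\label{en}
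\frac{d\cE}{d\tau}\leq-(mk_0-C_0)\cE+C_m\cE^{1/2},
\end{equation}
with $C_0$ independent of $m$. We choose $m\geq j+50$ with $mk_0\geq C_0+1$, then $\mathsf M$ large, and then $\delta_1$ small. This closes the bootstrap.

\smallskip
\emph{Step 4: conclusion.} By Step 1, $\Psi$ is bounded in $X^{j+40}$. Lemma~\ref{slow} and Taylor's formula give
\[
\|\partial_\tau\Psi-\bL\Psi\|_{X^j}\leq C\big(\|\Psi\|_{X^{j+10}}^2+\epsilon\big),
\]
and \eqref{main} follows by interpolation. Finally, \eqref{en} holds at each higher order, with a constant depending on the norm of the preceding order. By induction all derivatives of $\cY$ remain bounded on finite intervals. So the solution is smooth up to $\tau_2$, and the local theory for the semilinear equation continues it further.
\end{proof}

\section{The unstable space}\label{sec.lin}

We complexify $X^j$ when we speak of the spectrum of $\bL$.

\begin{lemma}\label{split}
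For $j$ large, $\bL$ generates a strongly continuous semigroup on $X^j$. The sum $E$ of its generalized eigenspaces with $\re\lambda\geq0$ is finite dimensional, consists of smooth functions, and does not depend on $j$. If $\bP$ is the spectral projection onto $E$, there is $\eta\in(0,\gamma/2)$ such that
\begin{equation}\label{decay}
\|e^{\tau\bL}(1-\bP)\|_{X^j\to X^j}\leq Ce^{-2\eta\tau},\qquad\tau\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $(\dot H,\dot Z,z)$ solve the linear system, and let $\bT$ and $h$ be those of the profile. Then $\bT\dot H-\dot H=-\sqrt{1-v^2}\,\dot Z$, and
\begin{equation}\label{corr}
\phi=e^{-\tau}(\partial_t\Phi_*)\dot H
\end{equation}
solves the linearization of \eqref{euler}. So the system is equivalent to $\bT z=\gamma z$ together with a wave equation for $\dot H$. The latter has smooth coefficients independent of $\tau$, and principal part $\ell\bT^2-\Delta_h$. Since $\ell\geq1$, \eqref{out} shows that all characteristics leave $\cB$. Solutions are obtained by extending the coefficients and the data, solving and restricting. This defines the semigroup.

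Step 3 of the preceding proof, applied to $\int_\cB\ell|\nabla^j\bT\dot H|^2+|\nabla^{j+1}\dot H|^2+|\nabla^jz|^2$, gives for large $j$
\[
\|e^{\tau\bL}\Psi\|_{X^j}\leq C_je^{-\tau}\|\Psi\|_{X^j}+C_{j,\tau}\|\Psi\|_{X^{j-1}} .
\]
The embedding $X^j\subset X^{j-1}$ is compact. By Hennion's theorem \cite{He}, such an inequality implies that the essential spectral radius of $e^{\bL}$ is at most $e^{-1}$. The semigroup is therefore quasi-compact, which gives $\dim E<\infty$ and \eqref{decay} (see \cite[Section V.3]{EN}). The spectral projections in $X^{j+1}$ and $X^j$ agree on $X^{j+1}$, which is dense in $X^j$. Hence they have the same range.
\end{proof}

For $d=4$, let $\psi_0,\dots,\psi_4$ be the eigenfunctions with eigenvalue $1$ which correspond, through \eqref{corr}, to the translations $\partial_\mu\Phi_*$. The transport part of the semigroup has norm at most $e^{\gamma\tau}$ on $L^\infty$, and $\gamma<1$. So by Proposition~\ref{rate} the $\psi_\mu$ span all the generalized eigenspaces with $\re\lambda\geq1$. Let $\varphi_1,\dots,\varphi_{n_0}$ be a real basis of the sum of the generalized eigenspaces with $0\leq\re\lambda<1$, still for $d=4$. In higher dimension we regard $\varphi_i$ and $\psi_\mu$ as functions independent of $y$.

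\begin{proposition}\label{basis}
For every $d\geq4$, a basis of $E$ is given by
\[
\varphi_i\quad(1\leq i\leq n_0),\qquad\psi_\mu\quad(0\leq\mu\leq4),\qquad y_i\psi_\mu\quad(1\leq i\leq d-4,\ 0\leq\mu\leq4).
\]
The functions $y_i\varphi_{i'}$ span an $\bL$-invariant subspace of $\ker\bP$.
\end{proposition}

\begin{proof}
By \eqref{eqH} and \eqref{eqZ}, $\bL=\bL'-y\cdot\nabla_y+\mathsf A(\xi')\Delta_y$, where $\bL'$ is the four dimensional operator and $\mathsf A$ is a matrix. Hence $\bL\partial_{y_i}=\partial_{y_i}(\bL+1)$, and $\bL(y_i\varphi)=y_i(\bL'-1)\varphi$ if $\varphi$ does not depend on $y$. This proves the last assertion, and shows that the listed functions belong to $E$. They are clearly independent.

Let $\varphi\in E$ be a generalized eigenfunction with eigenvalue $\lambda$. Each $y$-derivative raises the eigenvalue by $1$, and $E$ is finite dimensional. So all $y$-derivatives of high order vanish. The sections of $\cB$ at fixed $\xi'$ are balls, hence $\varphi$ is a polynomial in $y$, of some degree $n$. Its $y$-derivatives of order $n$ are generalized eigenfunctions of $\bL'$ with eigenvalue $\lambda+n$. If $n\geq1$, Proposition~\ref{rate} forces $n=1$ and $\lambda=0$, and each $\partial_{y_i}\varphi$ is a combination of the $\psi_\mu$. After subtracting a combination of the $y_i\psi_\mu$, we are left with the case $n=0$.
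\end{proof}

\section{The choice of the singular point}\label{sec.top}

We now prove Theorem~\ref{thm2}. Fix $1<\rho_1<\rho_2<\rho_0$. The objects $E$, $\bP$, $\varphi_i$, $n_0$ refer to $\cB(\rho_1)$. We set
\[
d_0(p)=4+n_0
\]
and assume that $d\geq d_0(p)$. We fix a large $j$, and take $m$ and $\eta$ from Proposition~\ref{apriori} and Lemma~\ref{split}. Given a small $\delta>0$, we define $\tau_0$ by $e^{-\gamma\tau_0}=\delta^2$.

\subsection{The reference solution}
Fix $\Theta>2\sup|\log H_*|$, the supremum being taken over $\cB(\rho_0)$. There is a smooth solution $\Psi_1(s)$ of $\partial_s\Psi_1=\bL\Psi_1$ on $[-\Theta,\Theta]\times\overline{\cB(\rho_0)}$, linear in $y$, such that
\[
\Psi_1(0)=\sum_{i=1}^{n_0}y_i\varphi_i\quad\text{on }\cB(\rho_1).
\]
To obtain it, solve backwards to $s=-\Theta$ in the finite dimensional space spanned by the $y_i\varphi_{i'}$, extend the coefficients of the $y_i$ smoothly in $\xi'$, and solve forwards.

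Let $u_\sharp$ be the solution in Minkowski space with $\Psi=\delta\Psi_1(-\Theta)$ at $\tau=\tau_0-\Theta$. We apply Proposition~\ref{apriori} on $\cB(\rho_0)$, and Duhamel's formula. For any given large $j'$ and for $\delta$ small, $u_\sharp$ exists for $|\tau-\tau_0|\leq\Theta$ and satisfies
\begin{equation}\label{ref}
\Psi(\tau)=\delta\Psi_1(\tau-\tau_0)+O(\delta^{3/2})\quad\text{in }X^{j'} .
\end{equation}
In particular $u_\sharp$ is smooth on the truncated cone
\[
\mathcal C=\big\{t<0:\ |x|\leq\rho_2|t|,\ \ \big|\tau_0+\log|t|\big|\leq\Theta/2\big\}.
\]
Let $F$ be a smooth compactly supported extension of its Cauchy data on the base of $\mathcal C$. It is enough to prove Theorem~\ref{thm2} with this base in place of the unit ball, and then to rescale. The singular point will have time coordinate $O(\delta e^{-\tau_0})$, which gives $t_*<1$ after rescaling because $\rho_2>1$.

\subsection{A family of frames}
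We equip $E$ with a Euclidean norm such that $\langle\bL\vartheta,\vartheta\rangle\geq-\frac\eta2|\vartheta|^2$. By Proposition~\ref{basis}, each $\vartheta\in E$ can be written
\[
\vartheta=\sum a_i\varphi_i+\sum a'_\mu\psi_\mu+\sum a''_{i\mu}y_i\psi_\mu .
\]
We associate with it the Poincar\'e transformation $\mathcal P_\vartheta=\mathcal P^1\circ\mathcal P^2$. Here $\mathcal P^1$ translates $x''$ by $e^{-\tau_0}a$, where $a=(a_1,\dots,a_{n_0},0,\dots,0)$, and $\mathcal P^2$ is the flow at time $\delta$ of the Killing field
\[
\sum e^{-\tau_0}a'_\mu\partial_\mu+\sum a''_{i\mu}\big(x''_i\partial_\mu\pm x^\mu\partial_{x''_i}\big).
\]
We take $|\vartheta|\leq r_0$, where $r_0$ is independent of $\delta$ and so small that $\overline{\cB(\rho_1)}+(0,a)\subset\cB(\rho_2)$.

Let $\Psi_\vartheta$ denote the variables of Section~\ref{sec.av} for $u_\sharp\circ\mathcal P_\vartheta$, on $\cB(\rho_1)$. The map $\mathcal P^1$ preserves the profile, and changes $\Psi_1(0)$ into $\Psi_1(0)+\sum a_i\varphi_i$. By \eqref{corr}, $\mathcal P^2$ changes the profile at $\tau_0$ by $\delta\sum a'_\mu\psi_\mu+\delta\sum a''_{i\mu}y_i\psi_\mu+O(\delta^2)$. It changes the perturbation \eqref{ref} by $O(\delta^2)$, since $Z$, $A$, $B$ transform as scalars and $\epsilon=\delta^2$. Taking $j'$ large, we get
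\begin{equation}\label{init}
\Psi_\vartheta(\tau_0)=\delta\big(\Psi_1(0)+\vartheta\big)+O(\delta^{3/2})\quad\text{in }X^{m+10},\qquad\bP\Psi_1(0)=0 .
\end{equation}

Now let $g$ and $f$ be as in Theorem~\ref{thm2}, with $m_0$ large and $\delta_0$ small in terms of $\delta$. By continuous dependence, the solution $u$ exists on $\mathcal C$, and is as close to $u_\sharp$ as we wish in $C^{m+20}$. We compose $\mathcal P_\vartheta$ on the right with a linear map close to the identity, so that the pull-back of $dt^2-g$ is the Minkowski metric at the origin. The Gram--Schmidt procedure gives such a map, continuous in $\vartheta$. From now on $\Psi_\vartheta$ refers to $u$ in these coordinates. Then Section~\ref{sec.av} applies, and \eqref{init} remains true.

\subsection{The topological argument}
Let $\mu(\tau)=\delta e^{-\eta(\tau-\tau_0)}$, so that $\epsilon\leq\mu^2$. Let $\tau(\vartheta)\in[\tau_0,\infty]$ be the first time at which
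\[
|\bP\Psi_\vartheta(\tau)|\geq\tfrac12r_0\,\mu(\tau).
\]
Suppose that $\|\Psi_\vartheta\|_{X^j}\leq C_1\mu$ on some interval $[\tau_0,\tau]$. By \eqref{main}, \eqref{decay} and \eqref{init},
\[
\|(1-\bP)\Psi_\vartheta(\tau)\|_{X^j}\leq C\mu(\tau)+C(1+C_1^{3/2})\int_{\tau_0}^\tau e^{-2\eta(\tau-s)}\mu(s)^{3/2}\,ds .
\]
The last integral is $O(\delta^{1/2}\mu(\tau))$. We choose $C_1$ large and then $\delta$ small. A continuity argument and Proposition~\ref{apriori} show that the solution exists up to $\tau(\vartheta)$, and slightly beyond if this time is finite, and that $\|\Psi_\vartheta\|_{X^j}\leq C_1\mu$ up to $\tau(\vartheta)$.

Assume that $\tau(\vartheta)<\infty$ for all $|\vartheta|\leq r_0$. If $|\bP\Psi_\vartheta|=r_0\mu/2$ at $\tau(\vartheta)$, then at this time \eqref{main} gives
\[
\frac d{d\tau}\frac{|\bP\Psi_\vartheta|}\mu\geq\frac{\eta r_0}4-C\delta^{1/2}>0 .
\]
Otherwise $|\bP\Psi_\vartheta(\tau_0)|>r_0\delta/2$, and $\tau(\cdot)=\tau_0$ near $\vartheta$. In both cases $\tau(\cdot)$ is continuous at $\vartheta$. Hence
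\[
\vartheta\longmapsto\frac{\bP\Psi_\vartheta(\tau(\vartheta))}{|\bP\Psi_\vartheta(\tau(\vartheta))|}
\]
is a continuous map from the ball $|\vartheta|\leq r_0$ to the unit sphere of $E$. On the boundary of the ball, \eqref{init} shows that $\tau(\vartheta)=\tau_0$ and that this map is $O(\delta^{1/2})$-close to $\vartheta/r_0$. It has degree one there, which contradicts Brouwer's theorem.

So $\tau(\vartheta)=\infty$ for some $\vartheta$, and then $\Psi_\vartheta(\tau)\to0$ in $X^j$. Let $(t_*,x_*)$ be the origin of the corresponding coordinates. By \eqref{out}, its backward light cone is covered by $\mathcal C$ and by the region $\tau\geq\tau_0$, $\xi\in\cB(\rho_1)$. In this region $e^{-\tau}\asymp t_*-t$ and
\[
|u|=\big(e^{\beta\tau}/Z_*\big)^\alpha(1+o(1))\qquad(\tau\to\infty).
\]
Since $u$ does not vanish on either set, Theorem~\ref{thm2} follows.
\qed

\section{Compact manifolds and random data}\label{sec.man}

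We prove Theorem~\ref{thm1} and Remark~\ref{dense}, with $s_0=m_0+d$. Take normal coordinates at a point of $M$, and for small $T$ put
\[
F_T(x)=\big(T^{-\alpha}F_1(x/T),\ T^{-\alpha-1}F_2(x/T)\big),
\]
where $F=(F_1,F_2)$ is given by Theorem~\ref{thm2}. Then $\|F_T\|_{\cH^{s'}}\leq C_{s'}T^{d/2-\alpha-s'}$ for all $s'\geq1$. If $u$ solves \eqref{nlw}, then $T^\alpha u(Tt,Tx)$ solves the same equation for the metric $g(Tx)$, which tends to the Euclidean metric as $T\to0$. By Theorem~\ref{thm2} and the Sobolev embedding, there is $c_0>0$ such that for small $T$
\begin{equation}\label{ball}
\|f-F_T\|_{\cH^s}<c_0T^{-\alpha}\quad\Longrightarrow\quad T_{\max}(f)\leq T ,
\end{equation}
provided that $f$ is smooth. Indeed, a smooth solution on $[0,T]\times M$ would be bounded, and would agree in the cone with the unbounded solution of Theorem~\ref{thm2}. The set $\{T_{\max}>T\}$ is open in $\cH^s$ and smooth data are dense, so \eqref{ball} holds for all $f\in\cH^s$. This proves the deterministic statements.

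The law of a nondegenerate randomization charges every ball of $\cH^s$. To see this, we may assume that the centre of the ball is a finite combination of the $e_n$. By Chebyshev's inequality, a sufficiently remote tail of \eqref{rand} is small with probability at least $1/2$. The finitely many other coefficients are independent of the tail, and are close to any prescribed values with positive probability. This proves \eqref{pos}.

In the Gaussian case, the polynomial bound on $|a_n|^{-1}$, $|b_n|^{-1}$ and Weyl's law show that some $\cH^{s'}$ embeds in the Cameron--Martin space. Hence $\|F_T\|_{\rm CM}\leq CT^{-s'}$. The Cameron--Martin formula and the symmetry of a centred ball give
\[
\mathbb P\big(\|f^\omega-F_T\|_{\cH^s}<c_0T^{-\alpha}\big)\geq e^{-\frac12\|F_T\|_{\rm CM}^2}\ \mathbb P\big(\|f^\omega\|_{\cH^s}<c_0T^{-\alpha}\big).
\]
The last probability tends to $1$, so \eqref{ball} gives the lower bound in \eqref{tail}. Finally, $H^s(M)$ is an algebra, so $T_{\max}(f)\geq C^{-1}(1+\|f\|_{\cH^s})^{1-p}$. The upper bound then follows from Fernique's estimate $\mathbb P(\|f^\omega\|_{\cH^s}>\lambda)\leq Ce^{-\lambda^2/C}$.
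\qed

\end{document}
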